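\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\uS}{\underline S}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Scattering beyond the ground state energy and blow-up for the energy-critical Zakharov system}
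\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Zakharov system on $\R^4$. Fix any bound on the Schr\"odinger mass, and any bound on the wave mass smaller than that of the ground state. We prove that global well-posedness and scattering then hold, without symmetry, up to an energy strictly above the ground state energy. In particular they hold in the closed potential well. Neither inequality defining this well can be relaxed. For larger wave mass, radial solutions with at most the ground state energy blow up in finite time, and no solution below that energy is global and bounded.
\end{abstract}

\maketitle

\section{Introduction}

The Zakharov system \cite{Z} couples the envelope $u$ of Langmuir waves in a plasma to the fluctuation $\Re V$ of the ion density. We consider it in first order form on $\R^4$:
\begin{equation}\label{Zak}
i\p_tu+\Delta u=\Re(V)u,\qquad i\p_tV+|\na|V=-|\na||u|^2,\qquad (u,V)(0)=(f,g).
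\end{equation}
The conserved mass and energy are
\[
M(u)=\int|u|^2dx,\qquad E_Z(u,V)=\int\tfrac12|\na u|^2+\tfrac14|V|^2+\tfrac12\Re(V)|u|^2\,dx.
\]
Dimension four is energy-critical, as it is for the focusing cubic Schr\"odinger equation (NLS), the subsonic limit of \eqref{Zak}. Let
\[
W=(1+|x|^2/8)^{-1},\qquad W_{\la,y}=\la W(\la(x-y)),\qquad \be=\|W^2\|_2=\|\na W\|_2 .
\]
The multiples of $W_{\la,y}$ are the extremisers of the Sobolev inequality $\be\|u\|_4^2\le\|\na u\|_2^2$. They determine the scattering threshold for NLS \cite{KM,D}. The ground states $(e^{i\vartheta}W_{\la,y},-W_{\la,y}^2)$ are static solutions of \eqref{Zak} with energy $\be^2/4$. Note that $W\notin L^2$.

Candy, Herr and Nakanishi \cite{CHN23} proved that \eqref{Zak} is locally well-posed in $H^s\times H^\ell$ when
\begin{equation}\label{range}
\ell\ge0,\qquad \max\{\ell-1,\tfrac{\ell+1}2\}\le s\le\ell+2,\qquad (s,\ell)\ne(2,0),(2,3).
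\end{equation}
The large data theory has been developed in the potential well
\[
E_Z(f,g)<E_Z(W,-W^2),\qquad \|g\|_2\le\be .
\]
There Guo and Nakanishi \cite{GN} proved scattering for radial data, and Candy, Herr and Nakanishi \cite[Theorem 1.1]{CHN} proved global well-posedness without symmetry. Candy \cite{C} reduced non-radial scattering to a rigidity statement, which Candy and Nakanishi \cite{CN} have recently proved. All these results need the strict energy inequality. Our main theorem reaches the ground state energy and passes it.

\begin{theorem}[Scattering beyond the ground state energy]\label{main}
Let $A>0$ and $0<B<\be$. There is $\e=\e(A,B)>0$ with the following property. Let $(s,\ell)$ satisfy \eqref{range} and $s\ge1$, and let $(f,g)\in H^s\times H^\ell$ satisfy
\[
M(f)\le A,\qquad \|g\|_2\le B,\qquad E_Z(f,g)\le E_Z(W,-W^2)+\e .
\]
Then \eqref{Zak} has a unique solution $(u,V)\in C(\R;H^s\times H^\ell)$ with $u\in L^2(\R;W^{\frac12,4})$. The flow map is locally Lipschitz, $\sup_t\|V(t)\|_2\le\be-\e$, and $(e^{-it\Delta}u(t),e^{-it|\na|}V(t))$ converges in $H^1\times L^2$ as $t\to\pm\infty$.
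\end{theorem}

\begin{corollary}[The closed well]\label{closed}
If $(f,g)\in H^1\times L^2$, $E_Z(f,g)\le E_Z(W,-W^2)$ and $\|g\|_2\le\be$, then the solution is global and scatters.
\end{corollary}

For $\|g\|_2>\be$ and energy below the ground state, radial solutions cannot be global and bounded \cite{GN}. The non-radial version of this statement is left open in \cite{CHN}, and blow-up in this region is listed as a remaining question in \cite{CN}. Krieger and Schmid \cite{KS} constructed particular blow-up solutions concentrating a ground state. In dimensions two and three, Liu \cite{L} has shown that radial solutions of negative energy blow up in finite time, sharpening a theorem of Merle \cite{Me}. We prove the following.

\begin{theorem}[Blow-up]\label{blow}
Let $(f,g)\in H^1\times L^2$ with $\|g\|_2>\be$. In each time direction:
\begin{enumerate}
\item if the data are radial and $E_Z(f,g)\le E_Z(W,-W^2)$, the solution blows up in finite time;
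\item if $E_Z(f,g)<E_Z(W,-W^2)$, with no symmetry assumed, the solution blows up in finite time or is unbounded in $H^1\times L^2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
For every $\e>0$ there are smooth radial data with $M(f)<\e$, $\|g\|_2<\be$ and $E_Z(f,g)<E_Z(W,-W^2)+\e$ whose solution blows up before time $\e$.
\end{theorem}

Theorem \ref{blow}(i) applies to truncations of $(\alpha W,-\alpha^2W^2)$ for every $\alpha>1$. Thus neither inequality in Corollary \ref{closed} can be relaxed, and the $\e$ in Theorem \ref{main} must depend on $B$. We do not obtain an explicit $\e(A,B)$, and we do not exclude the second alternative in Theorem \ref{blow}(ii).

The main difficulty in Theorem \ref{main} is that the energy no longer keeps $\|V(t)\|_2$ away from $\be$, so the uniform Strichartz estimate of \cite{CHN} does not apply. Since $W\notin L^2$, the function $u(t)$ must be dispersed whenever $\|V(t)\|_2$ is close to $\be$. We show that $\|V\|_2$ then stays close to $\be$ at all times, which contradicts $\|g\|_2\le B$. Away from the set
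\[
\cW=\{-W_{\la,y}^2:\la\ge1,\ y\in\R^4\},
\]
the component $V$ is almost a free wave. To prove this we identify how the Strichartz estimate can degenerate at mass $\be$, and treat the degenerate case by a supersonic limit. Near $\cW$, a localised virial identity shows that the solution passes at most once and stays dispersed.

The use of the virial near the ground states is modelled on Duyckaerts--Merle \cite{DM} and on the one-pass argument of Nakanishi--Schlag \cite{NS}; see \cite{GN3} for the three-dimensional Zakharov system above its ground state. Once $\|V\|_2$ is controlled, we follow the scheme of \cite{C,CN}. The shrinking radius in the proof of finite time blow-up is due to Liu \cite{L}.

\subsection{Organisation of the paper}
Section \ref{s:pre} recalls the known estimates and the variational structure. Section \ref{s:vir} contains the virial estimates, and Section \ref{s:disp} treats dispersed solutions. We bound the wave mass in Section \ref{s:bound} and prove Theorem \ref{main} in Section \ref{s:scat}. Theorems \ref{blow} and \ref{sharp} are proved in Section \ref{s:blow}.

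\section{Preliminaries}\label{s:pre}

\subsection{Notation and local theory}
For $U=(u,V)$ we write
\[
v=\Re V,\qquad \phi=-|\na|^{-1}\Im V,\qquad \rho=|u|^2,\qquad \nu=V+\rho,\qquad j=\Im(\bar u\na u).
\]
A \emph{solution} on $I$ belongs to $C(I;H^1\times L^2)$ and has $u\in L^2_{loc}(I;W^{\frac12,4})$. We use the following facts from \cite{CHN23} and \cite[Theorem 1.2]{CHN}. The maximal solution is unique, depends on the data in a locally Lipschitz way, and keeps any additional regularity in the range \eqref{range}. It can be continued as long as $\|u\|_{H^1}$ is bounded and $\|V\|_2$ is bounded by a constant less than $\be$. Under these bounds, uniqueness also holds with $H^{3/4}$ in place of $H^1$. A global solution with $u\in L^2(\R;W^{\frac12,4})$ scatters in $H^1\times L^2$ (see also \cite[Section 1]{C}).

It therefore suffices to take $(s,\ell)=(1,0)$. Time is reversed by $U(t)\mapsto\overline{U}(-t)$. Since $\p_t\rho=-2\dv j$,
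\begin{equation}\label{flux}
\Big|\frac d{dt}\int h\rho\,dx\Big|\le2\|\na h\|_\infty\|j\|_1 .
\end{equation}

Let $m(f)=\sup_y\int_{|x-y|<1}|f|^2$. For a bounded sequence in $H^1$, the conditions $m(f_n)\to0$ and $\|f_n\|_3\to0$ are both equivalent to the weak convergence to zero of all sequences of translates. We call a bounded sequence in $H^1$ \emph{dispersed} if
\[
\sup_{t\ge0}\|e^{it\Delta}f_n\|_3\to0 .
\]

\subsection{Function spaces and Strichartz estimates}
We use the spaces of \cite[Section 2]{CHN}. Let $u_\la$ be the inhomogeneous Littlewood--Paley pieces, $\dot P_\la$ the homogeneous projections, and $C_{\le\mu}$ a smooth cutoff to $|\tau+|\xi|^2|\lec\mu$. Set
\begin{align*}
\|u\|_{S^s}^2&=\sum_\la\big(\la^s\|u_\la\|_{L^\infty_tL^2_x\cap L^2_tL^4_x}+\la^{s-1}\|(i\p_t+\Delta)u_\la\|_{L^2_{t,x}}\big)^2,\\
\|F\|_{N^s}^2&=\sum_\la\big(\la^s\|C_{\le(\la/2^8)^2}F_\la\|_{L^2_tL^{4/3}_x}+\la^{s-1}\|F_\la\|_{L^2_{t,x}}\big)^2,\\
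\|u\|_{\uS^s}^2&=\sum_\la\la^{2s}\|u_\la\|_{L^\infty_tL^2_x}^2+\|(i\p_t+\Delta)u\|_{N^s}^2,\\
\|V\|_Y&=\|V\|_{L^\infty_tL^2_x}+\|(i\p_t+|\na|)V\|_{L^2_tH^{-1}_x}.
\end{align*}
We omit the index when $s=\frac34$. In $S^s(I)$ and $Y(I)$ the norms are taken over $I\times\R^4$. Extension by free solutions shows that they are equivalent to the restriction norms.

Let $\cI_0$ be the Schr\"odinger Duhamel operator from an arbitrary initial time $t_0$. By \cite[Lemmas 2.1, 2.2]{CHN}, $\uS\subset S\subset L^2_tW^{\frac12,4}_x$, and $e^{it\Delta}:H^{3/4}\to\uS$ and $\cI_0:N\to\uS$ are bounded. We also have
\begin{gather}
\|\Re(V)u\|_N\lec\|V\|_Y\|u\|_S,\label{bilS}\\
\Big\|\int_{t_0}^te^{i(t-t')|\na|}|\na|(\bar uw)\,dt'\Big\|_Y\lec\|u\|_{S^{1/2}}\|w\|_{S^{1/2}},\label{bilW}\\
\|\dot P_\mu|u|^2\|_{L^1_tL^{12/7}_x}\lec\mu^{-1/3}\big(\|u\|_{L^\infty_tL^2_x}+\|(i\p_t+\Delta)u\|_{L^2_tL^{4/3}_x}\big)^2,\label{bilR}
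\end{gather}
by \cite[Theorem 3.1]{CHN}, \cite[Proposition 6.2]{CHN23} and \cite[Theorem 4.2]{CHN} respectively.

Let $K(V,I)$ be the least $K$ such that, for all $t_0\in I$, $f\in H^{3/4}$ and $F\in N$, the problem
\[
(i\p_t+\Delta-\Re V)u=F,\qquad u(t_0)=f
\]
has a solution with $\|u\|_{S(I)}\le K(\|f\|_{H^{3/4}}+\|F\|_N)$. Solutions in $C_tL^2_x\cap L^2_tL^4_x$ are unique, because the $L^2$ norm of a difference is conserved. By \eqref{bilS} and a Neumann series, there is $c>0$ such that
\begin{equation}\label{pert}
\|V'-V\|_{Y(I)}\le c/K(V,I)\quad\Longrightarrow\quad K(V',I)\le2K(V,I).
\end{equation}

A \emph{free wave} is a function $\Gamma=e^{it|\na|}g$ with $g\in L^2$. A \emph{profile} is a sequence $\la_n^2\Gamma(\la_n(t-t_n),\la_n(x-x_n))$. By \cite{BG} (see \cite[Section 6.2]{CHN}), a bounded sequence of free waves has a subsequence of the form
\begin{equation}\label{prof}
\Gamma_n=\sum_{i=1}^J\Gamma_n^i+R_n^J,\qquad \lim_{J\to\infty}\limsup_{n\to\infty}\|R_n^J\|_{L^\infty_t\dot B^{-1}_{4,\infty}}=0,
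\end{equation}
where the $\Gamma^i_n$ are asymptotically orthogonal profiles and the squared $L^2$ norms decouple.

The four parts of the next theorem are, in order, Theorems 6.1 and 6.4, Theorem 5.1 (summed over frequencies), Lemma 6.6, and property (A1) of \cite{CHN}. All operator norms are uniform in $t_0$.

\begin{theorem}[\cite{CHN}]\label{known}
Let $\Gamma,\Gamma'$ be free waves of $L^2$ norm at most $2\be$.
\begin{enumerate}
\item $K(\Gamma,\R)$ is finite, and it is uniformly bounded for $\|\Gamma\|_2\le B<\be$.
\item There is $\kappa>0$ such that $\|\cI_0\Re(\chi\Gamma)\|_{\uS\to S}\lec\|\chi\Gamma\|^\kappa_{L^\infty_tB^{-1}_{4,\infty}}$ whenever $\chi(t)$ is real and smooth, $|\chi|\le2$, and $\chi\Gamma$ has Fourier support in $|\tau|\le2|\xi|$.
\item For each $K_0$ there are $c,C>0$ such that $K(\Gamma,\R),K(\Gamma',\R)\le K_0$ and $\|\cI_0\Re(\Gamma)\,\cI_0\Re(\Gamma')\|_{\uS\to S}\le c$ imply $K(\Gamma+\Gamma',\R)\le C$.
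\item The operator norm in {\rm(iii)} tends to zero along two asymptotically orthogonal profiles.
\end{enumerate}
\end{theorem}

\subsection{Variational estimates}
Put
\[
k=\|\na u\|_2^2,\quad q=\|u\|_4^2,\quad \si=|q-\be|,\quad D=k+\|V\|_2^2,\quad \cE=2E_Z(U)-\tfrac12\be^2 .
\]
Completing the square as in \cite{GN} gives
\begin{equation}\label{en}
(k-\be q)+\tfrac12\|\nu\|_2^2=\tfrac12\si^2+\cE .
\end{equation}
Both terms on the left are nonnegative, so
\begin{equation}\label{Vq}
\big|\|V\|_2-q\big|\le\|\nu\|_2\le\si+\sqrt{2\cE_+}.
\end{equation}
If $\|V\|_2\le\be$, then
\begin{equation}\label{inner}
k-\be q\le k+\int v\rho=\cE+\tfrac12(\be^2-\|V\|_2^2),\qquad
\Big(1-\frac{\|V\|_2}\be\Big)k+\tfrac12\|V\|_2^2\le2E_Z .
\end{equation}
Cauchy--Schwarz gives the following variant of an inequality of Banica \cite{B}:
\begin{equation}\label{ban}
\|j\|_1^2\le M(u)\,(k-\|\na|u|\|_2^2)\le M(u)\,(k-\be q).
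\end{equation}
Fix a small absolute constant $\theta>0$. We often assume
\begin{equation}\label{H}
\cE\le\theta\min\{\si,1\}^2.\tag{H}
\end{equation}
By \eqref{en} and \eqref{ban}, this implies
\begin{equation}\label{Hcons}
\|\nu\|_2\le\si+\theta\min\{\si,1\},\qquad k-\be q\lec\si^2,\qquad\|j\|_1\lec M(u)^{1/2}\si .
\end{equation}

The form $\|\na w\|_2^2-\int W^2|w|^2$ is a compact perturbation of the $\dot H^1$ form. By the sharp Sobolev inequality it is nonnegative, with kernel $\mathbb CW$. Hence
\begin{equation}\label{gap}
\|\na w\|_2^2-\int W^2|w|^2\approx\dist_{\dot H^1}(w,\mathbb CW)^2 .
\end{equation}

\begin{lemma}\label{var}
{\rm(i)} If \eqref{H} holds and $\si\le\be$, there is a ground state $G$ with $\|U-G\|_{\dot H^1\times L^2}\lec\si$.

{\rm(ii)} A bounded sequence in $H^1$ along which $k-\be q\to0$ is dispersed.
\end{lemma}

\begin{proof}
After scaling and translating, the Bianchi--Egnell inequality \cite{BE} gives $\dist_{\dot H^1}(|u|,\R W)^2\lec\|\na|u|\|_2^2-\be q$. Applying \eqref{gap} to $|u|$ and then to $u$, we find $\alpha\in\mathbb C$, $\la$ and $y$ with
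\[
\|\na(u-\alpha W_{\la,y})\|_2^2\lec k-\be q .
\]
In (i), comparing $L^4$ norms gives $||\alpha|-1|\lec\si$, and the claim follows from \eqref{Hcons}.

In (ii), along a subsequence either $\alpha_n\to0$ or $\la_n\to\infty$, since $W\notin L^2$. In both cases $\|\na P_{\le\mu}u_n\|_2\to0$ for every $\mu$. Hence $u_n\to0$ in $\dot H^{2/3}\subset L^3$.
\end{proof}

\section{Virial estimates}\label{s:vir}

The wave equation reads $\p_tv=-\Delta\phi$, $\p_t\phi=-v-\rho$. Define the momentum density $p=j+v\na\phi$ and the stress tensor
\[
\mathbf T=2\Re(\na\bar u\otimes\na u)+\na\phi\otimes\na\phi+\big(v\rho+\tfrac12v^2-\tfrac12|\na\phi|^2\big)\mathrm{Id}.
\]
Direct differentiation gives
\begin{equation}\label{local}
\p_tp+\dv\mathbf T=\tfrac12\na\Delta\rho,\qquad \p_t(v\phi)+\tfrac12\Delta(\phi^2)=|\na\phi|^2-v^2-v\rho .
\end{equation}
By approximation with smooth solutions, these identities hold for all solutions, and $P=\int p$ is conserved.

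We localise the virial of \cite{Me,GN}. Fix a radial nonincreasing $\psi\in C_c^\infty$ with $\psi=1$ on $|x|\le1$ and $|x|^2|\Delta\psi|\le\frac13$; a slowly varying function of $\log|x|$ will do. With $\psi_R=\psi(\cdot/R)$, put
\[
J_R=\int\psi_R\,(x\cdot p+\tfrac32v\phi)\,dx .
\]
Hardy's inequality gives
\begin{equation}\label{Jbd}
|J_R|+R|\p_RJ_R|\lec R\,(\|j\|_1+\|v\|_2\|\Im V\|_2).
\end{equation}
By \eqref{local} we have $\p_tJ_R=Q_R$, where, with $r=|x|$,
\begin{equation}\label{QR}
\begin{split}
Q_R={}&\int\psi_R\big(2|\na u|^2+\tfrac52v\rho+\tfrac12v^2+\tfrac12|\na\phi|^2\big)
-\tfrac12\int\rho\,\Delta\dv(x\psi_R)-\tfrac34\int\phi^2\Delta\psi_R\\
&+\int r\p_r\psi_R\,\big(2|\p_ru|^2+|\p_r\phi|^2+v\rho+\tfrac12v^2-\tfrac12|\na\phi|^2\big).
\end{split}
\end{equation}
The unlocalised version is
\begin{equation}\label{Q}
Q=2(k-q^2)+\tfrac32\int\rho\Re\nu+\tfrac12\|\nu\|_2^2=5E_Z-\tfrac12k-\tfrac34\|V\|_2^2 .
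\end{equation}
The difference $Q_R-Q$ is a sum of quadratic and cubic forms. They are bounded, uniformly in $R$, with respect to the seminorm
\[
\tau_R(U)=\|(\na u,v,\na\phi)\|_{L^2(|x|>R)}+\|(u,\phi)\|_{L^4(|x|>R)} .
\]

\begin{lemma}\label{err}
If \eqref{H} holds and $\si\le\be$, then $|Q_R-Q|\lec\tau_R(U)\,\si$.
\end{lemma}

\begin{proof}
Here $D\lec1$, so $|Q_R-Q|\lec\tau_R(U)^2$. Both $Q_R$ and $Q$ vanish at a ground state, which is a static solution. Hence Lemma \ref{var}(i) also gives $|Q_R-Q|\lec(\tau_R(U)+\si)\si$. Take the smaller bound.
\end{proof}

\begin{lemma}\label{virin}
There are $\eta_0,L>0$ such that $Q_{L/\la}\gec\si$ whenever \eqref{H} holds, $q<\be$, $\cE\le\eta_0$ and $\|V+W_{\la,0}^2\|_2\le\eta_0$.
\end{lemma}

\begin{proof}
By scaling, take $\la=1$. Since $k-q^2\ge q\si$ and $\|\nu\|_2\le\frac76\si$, we have $Q\ge\frac14q\si+\frac12\|\nu\|_2^2$. Since $q+\|\nu\|_2\ge\|V\|_2\ge\be/2$ and $\si\le\be$, this gives $Q\gec\si$.

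Next,
\[
k-\int W^2\rho\le\cE+\tfrac12(\be^2-\|V\|_2^2)+\be\eta_0\lec\eta_0 .
\]
By \eqref{gap}, $u$ is within $O(\eta_0^{1/2})$ of a bounded multiple of $W$ in $\dot H^1$. So $\tau_L(U)$ is small if $L$ is large and $\eta_0$ is small, and Lemma \ref{err} applies.
\end{proof}

Now let $U$ be radial, and put $\mu=M(u)/R^2$ and $Z=-Q-\frac14\|\Im V\|_2^2$. The radial Sobolev inequality gives $\|\rho\|_{L^2(|x|>R)}\lec\mu^{3/4}k^{1/4}$. In \eqref{QR} we use $\p_r\psi_R\le0$, $|\na\phi|=|\p_r\phi|$ and $\|\phi/r\|_2\le\|\na\phi\|_2$, and obtain
\begin{equation}\label{rad}
-Q_R\ge Z-C(\mu^{3/4}D^{3/4}+\mu),\qquad Z\ge\tfrac12D-5E_Z .
\end{equation}

\begin{lemma}\label{virout}
There is $L_0$ such that, if $U$ is radial, \eqref{H} holds, $q>\be$ and $R^2\ge L_0M(u)$, then
\[
-Q_R\gec\Sigma:=\si+\min\{\si,1\}D,\qquad |J_R|\lec R(1+M(u)^{1/2})\Sigma .
\]
\end{lemma}

\begin{proof}
The second bound follows from \eqref{Jbd} and \eqref{Hcons}. Also $\|v\|_2\ge q-\|\nu\|_2\ge\be-\theta\min\{\si,1\}$ and $k\ge\be^2+\be\si$. Thus
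\[
Z\ge\tfrac12(k-\be^2)+\tfrac34(\|v\|_2^2-\be^2)-\tfrac52\cE\gec\si .
\]
Together with \eqref{rad}, this gives $Z\gec\Sigma$.

Suppose $\si\le\si_0$, with $\si_0$ and $\mu$ small. Then the $L^4(|x|>R)$ norm of $u$ is small, and so is that of the first component of the ground state $G$ in Lemma \ref{var}(i). As $|\na W|^2dx$ is absolutely continuous with respect to $W^4dx$, it follows that $\tau_R(G)$ and $\tau_R(U)$ are small. Lemma \ref{err} gives $-Q_R\ge Z/2$.

With $\si_0$ fixed, $\si\ge\si_0$ implies $Z\gec1+D$. Then \eqref{rad} gives $-Q_R\ge Z/2$ for small $\mu$.
\end{proof}

\section{Dispersed solutions}\label{s:disp}

Except in Lemmas \ref{single} and \ref{super}, in this section $U_n=(u_n,V_n)$ are solutions on $I_n=[0,T_n]$, uniformly bounded in $H^1\times L^2$, and $\Gamma_n=e^{it|\na|}V_n(0)$.

\subsection{Bounded Strichartz constants}
Since $v_nu_n$ is bounded in $L^1_x$, the dispersive estimate gives, as in Tao \cite{T},
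\begin{equation}\label{past}
\|e^{i(t-a)\Delta}u_n(a)-e^{it\Delta}u_n(0)\|_\infty\lec(t-a)^{-1}\qquad(a\in I_n,\ t>a).
\end{equation}

\begin{lemma}\label{restart}
If $e^{iT_n\Delta}u_n(0)$ is dispersed and $\|u_n(T_n)\|_3\to0$, then $u_n(T_n)$ is dispersed.
\end{lemma}

\begin{proof}
We need $m(e^{it_n\Delta}u_n(T_n))\to0$ for all $t_n\ge0$. If $t_n\to\infty$, use \eqref{past}. If $t_n$ converges, use that all translates of $u_n(T_n)$ tend weakly to zero.
\end{proof}

The next lemma is a variant of the energy dispersed theory in \cite{C}. The size of $V_n(0)$ enters only through $K$.

\begin{lemma}\label{small}
Suppose $K(\Gamma_n,I_n)$ is bounded. If $u_n(0)$ is dispersed, then $u_n$ is bounded in $S(I_n)$ for large $n$, and
\begin{equation}\label{free}
\sup_{t\in I_n}\big(\|u_n(t)\|_3+\|V_n(t)-\Gamma_n(t)\|_2\big)\to0 .
\end{equation}
The bound in $S(I_n)$ also holds if instead $T_n\to0$.
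\end{lemma}

\begin{proof}
Replace $I_n$ by the largest initial subinterval on which $\|V_n-\Gamma_n\|_Y\le\kappa$, where $\kappa>0$ is fixed so that \eqref{pert} applies. Then $u_n$ is bounded in $S(I_n)$. We shall prove that this $Y$ norm tends to zero. By continuity, the interval was then not shortened for large $n$.

Let $u_n(0)$ be dispersed, and take any $t_n\in I_n$ and $x_n\in\R^4$. Along a subsequence $t_n\to t_*\in[0,\infty]$, and $u_n(t_n+t,x_n+x)$ converges weakly in $H^1$, locally uniformly in $t$, to a function $u$ on $-t_*\le t\le0$. The limit solves a Schr\"odinger equation with a real potential in $L^\infty_tL^2_x$, so its mass is constant.

If $t_*<\infty$, then $u(-t_*)=0$. If $t_*=\infty$, then $u\in L^2_tL^4_x$, so $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to-\infty$ by the endpoint Strichartz estimate. The limit is zero, since $\|e^{-it\Delta}u(t)\|_\infty\lec|t|^{-1}$ by \eqref{past}. In both cases $u=0$. Hence $u_n\to0$ in $L^\infty_tL^3_x$.

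Let $w_n=P_{\le\mu}u_n$ and $F_n=|\na||w_n|^2$. By \eqref{bilW}, the source $|\na||u_n|^2-F_n$ contributes $O(\mu^{-1/4})$ to $\|V_n-\Gamma_n\|_Y$. It remains to treat $F_n$ for fixed $\mu$. First,
\[
\|F_n\|_{L^2_tH^{-1}_x}\le\|w_n\|_{L^2_tL^4_x}\|w_n\|_{L^\infty_tL^4_x}\to0 .
\]
Next, $F_n$ is bounded in $L^1_tL^{12/7}_x$ by \eqref{bilR}, and tends to zero in $L^\infty_tL^{12/7}_x$ by Bernstein's inequality. So it tends to zero in $L^{8/7}_tL^{12/7}_x$. The dual pair $(8,\frac{12}5)$ is wave admissible and $F_n$ has bounded frequency. Therefore its Duhamel integral tends to zero in $L^\infty_tL^2_x$.

If instead $T_n\to0$, the contribution of $F_n$ vanishes because $F_n$ is bounded in $L^\infty_tL^2_x$.
\end{proof}

\subsection{Strichartz estimates at the ground state mass}

\begin{lemma}\label{single}
Let $\Gamma_n$ be free waves with $\|\Gamma_n\|_2\le\be$ and $K(\Gamma_n,\R)\to\infty$. Along a subsequence,
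\[
\Gamma_n=\la_n^2\Gamma(\la_n(t-t_n),\la_n(x-x_n))+o(1)\quad\text{in }L^\infty_tL^2_x,\qquad \|\Gamma\|_2=\be,\quad\la_n\to\infty .
\]
Moreover, there is $T>0$ such that $K(\Gamma_n,\cdot)$ is bounded on each half-line $\pm\la_n(t-t_n)\ge T$.
\end{lemma}

\begin{proof}
Let $G$ be a free wave times a cutoff as in Theorem \ref{known}(ii), with $\|G\|_Y\le5\be$. There are absolute constants $c_0,C_0$ such that
\begin{equation}\label{besov}
\|G\|_{L^\infty_tB^{-1}_{4,\infty}}\le c_0\quad\Longrightarrow\quad K(G,\R)\le C_0 .
\end{equation}
Indeed, $\cI_0\Re G$ is bounded from $S$ to $\uS$ and small from $\uS$ to $S$. Its square is thus a contraction on $S$, and $1-\cI_0\Re G$ is invertible.

Apply \eqref{prof}. By \eqref{besov} there is a nonzero profile, say $\Gamma_n^1$. Suppose its norm is less than $\be$. Then $\Gamma_n^1$, $\sum_{i=2}^J\Gamma_n^i$ and $R_n^J$ have norm at most some $B'<\be$ for large $n$, with $B'$ independent of $J$. By Theorem \ref{known}(i), (iii) and (iv), $\limsup_nK(\sum_{i\le J}\Gamma_n^i,\R)$ is bounded independently of $J$. For large $J$, parts (ii) and (iii) then bound $K(\Gamma_n,\R)$, a contradiction. (This is the induction step of \cite[Section 6.3]{CHN}.)

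So the first profile has norm $\be$, and $R_n^1\to0$ in $L^2$. The case $\la_n\to0$ is excluded by \eqref{besov}, where the Besov norm is inhomogeneous. A finite positive limit is excluded by Theorem \ref{known}(i) and \eqref{pert}. Hence $\la_n\to\infty$.

Let $0<\kappa\ll1/C_0$. Choose a free wave $\Gamma'$ within $\kappa$ of $\Gamma$ whose data have Fourier transform in $C_c^\infty(\R^4\setminus0)$. Choose a real Schwartz function $\zeta$ with $|\zeta|\le1=\zeta(0)$ and compact Fourier support, and put $G=(1-\zeta(t/T_1))\Gamma'$. For large $T_1$, $G$ has Fourier support in $|\tau|\le2|\xi|$, and its $L^\infty_t\dot B^{-1}_{4,\infty}$ norm is as small as we wish, by the decay of $\Gamma'$.

Both properties pass to $G_n=\la_n^2G(\la_n(t-t_n),\la_n(x-x_n))$. Also $\|(i\p_t+|\na|)G_n\|_{L^2_tH^{-1}_x}=O(\la_n^{-1/2})$. Thus $K(G_n,\R)\le C_0$ for large $n$. For large $T$ and $n$ we have $\|\Gamma_n-G_n\|_Y\le2\kappa$ on both half-lines, and \eqref{pert} applies.
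\end{proof}

\subsection{The supersonic limit}
Between the two half-lines we use a spectral argument of RAGE type.

\begin{lemma}\label{super}
Let $\la_n\to\infty$, and let $(u_n,V_n)$ be bounded in $L^\infty(I;\dot H^1\times L^2)$ and satisfy
\begin{equation}\label{resc}
i\la_n^{-1}\p_tu_n+\Delta u_n=v_nu_n,\qquad i\p_tV_n+|\na|V_n=-|\na||u_n|^2 .
\end{equation}
Suppose that, for each $t\in I$, $V_n(t)\rightharpoonup V(t)$ and $H(t)=-\Delta+\Re V(t)$ is coercive on $\dot H^1$. Then $V$ is a free wave on $I$.
\end{lemma}

\begin{proof}
We may assume $I$ is bounded. The forms $\gamma_n(t)(a,b)=\langle a,u_n(t)\rangle\overline{\langle b,u_n(t)\rangle}$ on $\dot H^{-1}$ have bounded Hilbert--Schmidt norm. Let $\gamma$ be a weak limit point in $L^2(I;\mathrm{HS})$. For $a,b\in C_c^\infty$ and $H_n=-\Delta+v_n$,
\[
\p_t\gamma_n(a,b)=i\la_n\big[\gamma_n(H_na,b)-\gamma_n(a,H_nb)\big].
\]
By Rellich's theorem, $H_n(t)a\to H(t)a$ in $\dot H^{-1}$ for each $t$. Dividing by $\la_n$, we get $\gamma(Ha,b)=\gamma(a,Hb)$ for almost every $t$. By density and separability, for almost every $t$ this holds for all $a,b\in\dot H^{-1}\cap\dot H^1$.

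Fix such a $t$. By coercivity, $H^{1/2}:L^2\to\dot H^{-1}$ is an isomorphism, and it maps the domain of $H$ onto $\dot H^{-1}\cap\dot H^1$. So $\gamma(H^{1/2}\cdot,H^{1/2}\cdot)$ defines a compact self-adjoint operator on $L^2$ that commutes with $H$. If it were nonzero, $H$ would have an eigenvalue. Coercivity excludes eigenvalues $\le0$. Potentials in $L^2(\R^4)$ have no positive eigenvalues, by Ionescu--Jerison \cite{IJ}.

Thus $\gamma=0$, and $\int_I|\langle a,u_n\rangle|^2dt\to0$ for every $a$. By Rellich's theorem $u_n\to0$ in $L^2_tL^2_{loc}$. Hence $|u_n|^2\rightharpoonup0$ in $L^2_{t,x}$, and $V$ is free.
\end{proof}

\begin{theorem}\label{away}
Suppose that $u_n(0)$ is dispersed, and that $\|V_n(t)\|_2\le\be$ and $\dist_{L^2}(V_n(t),\cW)\ge\eta>0$ on $I_n$. Then \eqref{free} holds, and $u_n(T_n)$ is dispersed.
\end{theorem}

\begin{proof}
The last claim follows from \eqref{free} and Lemma \ref{restart}. It suffices to prove \eqref{free} along a subsequence. By Lemma \ref{small}, we may assume that Lemma \ref{single} applies. Let $a_n\le b_n$ be the points of $I_n$ nearest to $t_n-T/\la_n$ and $t_n+T/\la_n$. Lemma \ref{small} gives \eqref{free} on $[0,a_n]$.

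Consider $[a_n,b_n]$, assuming $a_n<b_n$. Its length tends to zero and $\p_tu_n$ is bounded in $H^{-1}$, so $\|u_n\|_3\to0$ uniformly there. Replacing $\Gamma$ by a time translate, we may suppose $t_n=a_n$. The functions
\[
(\tilde u_n,\tilde V_n)(t,x)=(\la_n^{-1}u_n,\la_n^{-2}V_n)(a_n+t/\la_n,\,x_n+x/\la_n)
\]
solve \eqref{resc} on $[0,\vartheta_n]$, where we may assume $\vartheta_n\to\vartheta\le2T$. Also $\tilde V_n(0)\to\Gamma(0)$. Since $\p_t\tilde V_n$ is bounded in $H^{-1}$, a subsequence of $\tilde V_n$ converges weakly in $L^2$, uniformly in time, to some $\tilde V$ with $\|\tilde V(t)\|_2\le\be$.

Suppose $-\Delta+\Re\tilde V(t)$ is not coercive for some $t<\vartheta$. The potential term is a compact form on $\dot H^1$, so there is $w\ne0$ with
\[
\|\na w\|_2^2\le-\int\Re\tilde V(t)|w|^2\le\be\|w\|_4^2 .
\]
Equality then holds in the Sobolev and Cauchy--Schwarz inequalities, so $\tilde V(t)=-W_{\mu,y}^2$ for some $\mu,y$. This has norm $\be$, so $\tilde V_n(t)$ converges strongly. As $\la_n\to\infty$, this contradicts $\dist(V_n,\cW)\ge\eta$.

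Lemma \ref{super} now gives $\tilde V=\Gamma$. Since $\|\tilde V_n\|_2\le\be=\|\Gamma\|_2$,
\[
\|\tilde V_n-\Gamma\|_2^2\le2\Re\langle\Gamma-\tilde V_n,\Gamma\rangle\to0
\]
uniformly on $[0,\vartheta_n]$. This proves \eqref{free} on $[a_n,b_n]$.

Finally, $u_n(b_n)$ is dispersed by Lemma \ref{restart}, and the free wave through $V_n(b_n)$ is $\Gamma_n+o(1)$. By Lemma \ref{single} and \eqref{pert}, Lemma \ref{small} applies on $[b_n,T_n]$.
\end{proof}

\section{A uniform bound for the wave mass}\label{s:bound}

\begin{theorem}\label{barrier}
Given $A>0$ and $B<\be$, there is $\delta>0$ such that every solution with $M(u)\le A$, $\|V(0)\|_2\le B$ and $\cE\le\delta^3$ satisfies $\|V(t)\|_2<\be-\delta$ throughout its lifespan.
\end{theorem}

\begin{proof}
Suppose not. After translating and possibly reversing time, we obtain $\delta_n\to0$ and solutions $U_n$ on $[0,T_n]$ with mass at most $A$, $\cE\le\delta_n^3$, and
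\[
\|V_n(t)\|_2\le\|V_n(0)\|_2=\be-\delta_n,\qquad\|V_n(T_n)\|_2\le B .
\]
For large $n$, \eqref{Vq} gives $q<\be$ and $\si\ge\delta_n/3$ on $[0,T_n]$. So \eqref{H} holds there, and $U_n$ is bounded in $H^1\times L^2$ by \eqref{en}. By \eqref{inner} and Lemma \ref{var}(ii), $u_n(0)$ is dispersed.

Let $d_n(t)=\dist(V_n(t),\cW)$. Since $\delta_n\le\be-\|V_n\|_2\le d_n$, the estimates \eqref{inner} and \eqref{ban} give
\begin{equation}\label{dn}
\|j_n\|_1+\|\Im V_n\|_2\lec d_n^{1/2}.
\end{equation}
Implicit constants in this proof depend only on $A$.

The function $\vartheta\mapsto\|\sin(\vartheta|\na|)W^2\|_2$ is continuous, vanishes only at $0$, and has a positive limit at infinity. So we can fix $0<\eta<\min\{\eta_0/4,\be-B\}$ such that
\begin{equation}\label{eta}
\|\sin(\vartheta|\na|)W^2\|_2\le2\eta\quad\Longrightarrow\quad\sup_{|t|\le|\vartheta|}\|(e^{it|\na|}-1)W^2\|_2\le\eta_0/2 .
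\end{equation}
Let $0<\eta'<\eta/6$ be a constant, chosen at the end. Throughout, $n$ is large.

\textbf{Step 1: Arrival near $\cW$.} There is a first time $a_n$ with $d_n(a_n)\le\eta'$. Otherwise Theorem \ref{away} would give $\|V_n(T_n)\|_2\to\be$ along a subsequence. The same theorem shows that $u_n(a_n)$ is dispersed. Choose $w_n=W^2_{\la_n,y_n}$ with $\la_n\ge1$ and $\|V_n(a_n)+w_n\|_2\le2\eta'$, and translate so that $y_n=0$.

Suppose that $\|V_n+w_n\|_2\le\eta_0$ on $[a_n,t]$. Then Lemma \ref{virin}, \eqref{Jbd} and \eqref{dn} give
\begin{equation}\label{pass}
\la_n\int_{a_n}^t\si\,dt'\lec d_n(a_n)^{1/2}+d_n(t)^{1/2}.
\end{equation}

\textbf{Step 2: Exit.} Since $\eta<\be-B$, there is a first time $b_n>a_n$ with $\|V_n(b_n)+w_n\|_2=\eta$. By \eqref{Hcons} and \eqref{pass}, $\int_{a_n}^{b_n}\|j_n\|_1dt\lec1$. Applying \eqref{flux} to translates of $\psi_R$ gives $\limsup_nm(u_n(b_n))\lec1/R$ for every $R\ge1$. By Lemma \ref{restart}, $u_n(b_n)$ is dispersed.

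\textbf{Step 3: Return.} There is a first time $c_n\ge b_n$ with $d_n(c_n)\le\eta'$. Otherwise Theorem \ref{away} would give $\|V_n(T_n)\|_2\ge\be-\eta-o(1)>B$.

By Theorem \ref{away}, on $[b_n,c_n]$ the function $V_n$ is within $3\eta'$ of a free wave $-e^{i(t-c_n)|\na|}W^2_{\mu_n,z_n}$. Taking imaginary parts at $t=b_n$ shows that $\vartheta=\mu_n(c_n-b_n)$ satisfies the hypothesis of \eqref{eta}. Consequently
\[
\|V_n+w_n\|_2\le\eta+6\eta'+\eta_0/2\le\eta_0\qquad\text{on }[a_n,c_n].
\]
Thus \eqref{pass} applies with $t=c_n$, and gives $\la_n\int_{a_n}^{c_n}\si\lec\sqrt{\eta'}$.

On the other hand, $|\p_t\langle v_n,w_n\rangle|=|\langle\Im\nu_n,|\na|w_n\rangle|\lec\la_n\si$. Using $\|V_n\|_2\le\|w_n\|_2$, we conclude that
\[
\eta^2=\|V_n(b_n)+w_n\|_2^2\le2\langle v_n(b_n)+w_n,w_n\rangle\lec\eta'+\la_n\int_{a_n}^{b_n}\si\,dt\lec\sqrt{\eta'} .
\]
This is false for small $\eta'$.
\end{proof}

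\section{Global well-posedness and scattering}\label{s:scat}

Fix $A,B$, and take $\delta$ from Theorem \ref{barrier}. Let $\cS$ be the set of global solutions with
\[
M(u)\le A,\qquad\cE\le\delta^3,\qquad\sup_t\|V(t)\|_2\le\be-\delta .
\]
By \eqref{inner}, $\cS$ is bounded in $L^\infty(\R;H^1\times L^2)$. By Theorem \ref{known}(i) and the last part of Lemma \ref{small}, $\|u\|_{S(I)}$ is bounded on $\cS$ for each compact interval $I$.

\subsection{Reduction to a precompact solution}
We extend the reduction in \cite{C} to the ground state energy. The argument uses only weak limits.

\begin{lemma}\label{weak}
Every sequence $U_n\in\cS$ has a subsequence that converges weakly in $H^1\times L^2$, at each time, to some $U\in\cS$. Both $M$ and $E_Z$ are lower semicontinuous along it. If $(M+E_Z)(U_n)\to(M+E_Z)(U)$, the convergence is strong at each time.
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli and Rellich, a subsequence converges to a distributional solution $U$, with $u\in S(I)$ for compact $I$. Then $u\in C_tH^{3/4}$, and $V\in C_tL^2$ by \eqref{bilW} and frequency truncation. By uniqueness and the continuation criterion, $U$ is a global solution.

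At a fixed time, $|u_n|^2-|u|^2-|u_n-u|^2\to0$ in $L^2$, and $|u_n-u|^2\rightharpoonup0$ in $L^2$. Hence
\[
E_Z(U_n)=E_Z(U)+E_Z(U_n-U)+o(1).
\]
Since $\limsup\|V_n-V\|_2\le\be-\delta$, the energy of $U_n-U$ is coercive by \eqref{inner}. The mass decouples in the same way, and the claims follow.
\end{proof}

Let $\cN$ be the set of $U\in\cS$ with $u\notin S([0,\infty))$. If $U\in\cS\setminus\cN$, then $m(u(t))\to0$ as $t\to\infty$, because this function is integrable and Lipschitz.

\begin{lemma}\label{crit}
There is $c_1>0$ such that $\liminf_{t\to\infty}m(u(t))>c_1$ for every $U\in\cN$.
\end{lemma}

\begin{proof}
Otherwise there are $U_n\in\cN$ and times $a_n$ with $m(u_n(a_n))\to0$. We may take $a_n$ so large that $e^{ia_n\Delta}u_n(0)$ is dispersed. Then $u_n(a_n)$ is dispersed by Lemma \ref{restart}. Choosing $b_n$ with $\|u_n\|_{S([a_n,b_n])}\ge n$ contradicts Lemma \ref{small}.
\end{proof}

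\begin{lemma}\label{compact}
Suppose $\cN$ contains a sequence with $\limsup\cE\le0$. Then there are $U\in\cS$ with $u\ne0$ and $\cE\le0$, and a path $x(t)$, such that $\{U(t,\cdot+x(t)):t\in\R\}$ is precompact in $H^1\times L^2$.
\end{lemma}

\begin{proof}
We first prove a claim: if $U_n\in\cS$ and $m(u_n(t))>c_1$ for all $t\ge0$, then some spatial translates of a subsequence converge weakly to an element of $\cN$.

For each integer $i\ge0$, choose a unit ball with centre $x_n^i$ in which $u_n(i)$ has mass at least $c_1$. Along a diagonal subsequence, $U_n(\cdot,\cdot+x_n^i)\rightharpoonup U^i\in\cS$, and each difference $x_n^i-x_n^{i'}$ converges or tends to infinity. Each $U^i$ has mass at least $c_1$. So at most $A/c_1$ of the sequences $x_n^i$ are mutually divergent, and infinitely many $U^i$ are translates of one solution. This solution has $m\ge c_1$ at arbitrarily large times, so it lies in $\cN$. The claim follows.

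By Lemma \ref{crit}, the claim applies to any sequence in $\cN$ after time translations. With Lemma \ref{weak}, it shows that $\cN\cap\{\cE\le0\}$ is nonempty and contains a minimiser $U^*$ of $M+E_Z$.

Apply the claim to $U^*(t_n+\cdot)$, for any $t_n\to\infty$. By minimality and Lemma \ref{weak}, the convergence is strong at each time. Hence the forward orbit of $U^*$ is precompact modulo translations. Let $U$ be one of these limits. Every $U(t)$, $t\in\R$, lies in the closure of the translates of that orbit, and has $m(u(t))\ge c_1$. Take for $x(t)$ the centre of a unit ball of mass at least $c_1/2$.
\end{proof}

\subsection{Rigidity}
The next proof adapts \cite{CN}. The distinction between supersonic and subsonic motion, the use of the absence of radiation, and inequality \eqref{CNineq} come from that paper.

\begin{lemma}\label{rigid}
No solution has the properties in the conclusion of Lemma \ref{compact}.
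\end{lemma}

\begin{proof}
Let $U$ be such a solution, with $x(0)=0$, and write $M=M(u)$. By \eqref{flux} and precompactness, $|x(t)-x(t')|\lec1+|t-t'|$. So there are $T_n\to\infty$ such that $x(T_nt)/T_n$ converges locally uniformly to a Lipschitz curve $X(t)$.

Let $w$ be a free wave whose data have Fourier transform in $C_c^\infty(\R^4\setminus0)$. Then $\|w(t)\|_\infty\lec\langle t\rangle^{-3/2}$. By precompactness, $\langle V,|\na|^{-1}w\rangle\to0$ as $t\to\pm\infty$. The wave equation therefore gives $\iint\rho w\,dx\,dt=0$. Apply this to $w(t/T_n,x/T_n)$. Dominated convergence gives
\[
\int_\R w(t,X(t))\,dt=0 .
\]
Rescaling $w$ around a point where $X$ has derivative $c$, we obtain $\int w(t,ct)\,dt=0$ for all such $w$. If $|c|>1$, this fails when $\widehat w(0,\xi)$ is a nonnegative bump at a point of the smooth hypersurface $|\xi|+c\cdot\xi=0$, $\xi\ne0$. So $X$ is $1$-Lipschitz. From now on let $c=X(1)$, so that $|c|\le1$.

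Write $[\,\cdot\,]$ for the average over $[0,T_n]$, and let $P_S=\int j$. Take $R=CT_n$ with $|x(t)|\le R/2$ on this interval. By precompactness, $Q_R=Q+o(1)$ uniformly there, and $J_R(T_n)-J_R(0)=T_nc\cdot P+o(T_n)$. Thus $[Q]=c\cdot P+o(1)$. Treating $\int x\psi_R\rho$ in the same way gives $Mc=2[P_S]+o(1)$. Since $P=P_S+\int v\na\phi$ and $|c|\le1$, Jensen's inequality yields
\[
[F]\le o(1),\qquad F:=Q-2|P_S|^2/M-\|v\|_2\|\Im V\|_2 .
\]

Since $\cE\le0$ and $\|V\|_2\le\be-\delta$, \eqref{Vq} gives $q<\be$, $\si\ge\delta/2$ and $\|\nu\|_2\le\si$. Also
\[
k-|P_S|^2/M=\|\na(e^{-ix\cdot P_S/M}u)\|_2^2\ge\be q,\qquad\|v\|_2\le q+\|\Re\nu\|_2 .
\]
Hence \eqref{Q} gives
\begin{equation}\label{CNineq}
F\ge2q\si-q\big(\tfrac32\|\Re\nu\|_2+\|\Im\nu\|_2\big)\ge\big(2-\tfrac{\sqrt{13}}2\big)q\si .
\end{equation}
By precompactness $\inf_tq>0$, which contradicts $[F]\le o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
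Let $\e\le\min\{\delta,\delta^3/2\}$. By Theorem \ref{barrier}, \eqref{inner} and the continuation criterion, the solution is global and belongs to $\cS$. By Lemmas \ref{compact} and \ref{rigid}, $\cE$ has a positive lower bound on $\cN$. After decreasing $\e$, neither the solution nor its time reversal lies in $\cN$. Thus $u\in S(\R)\subset L^2_tW^{\frac12,4}_x$. The remaining claims follow from the results recalled in Section \ref{s:pre}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
If $\|g\|_2<\be$, apply Theorem \ref{main}. If $\|g\|_2=\be$, then $k=\be q$ by \eqref{inner}. As $W\notin L^2$, this forces $f=0$, and $V$ is a free wave.
\end{proof}

\section{Blow-up}\label{s:blow}

Under the hypotheses of Theorem \ref{blow}, \eqref{Vq} gives $q>\be$ initially. By \eqref{en} and $W\notin L^2$, $\si$ never vanishes. So $q>\be$ and $\|V\|_2\ge\be$ throughout the lifespan. We consider positive times only.

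\subsection{Radial solutions}
We begin with a four-dimensional version of the argument of Liu \cite{L}.

\begin{lemma}\label{shrink}
Let $U$ be a radial solution with $M(u),E_Z(U)\le A$. There is $C_A$ such that, if $-J_{R_0}(t_0)\ge C_A(R_0+R_0^{-5})$, then $U$ blows up by time $t_0+CR_0$.
\end{lemma}

\begin{proof}
Put $D'=D+A$. By \eqref{Jbd}, $|J_R|+R|\p_RJ_R|\le C_1RD'$ with $C_1$ absolute. By \eqref{rad}, there is $\Lambda=\Lambda(A)$ such that $D'\ge\Lambda(1+R^{-6})$ implies $-Q_R\ge D'/4$.

Let $R(t)=R_0-(t-t_0)/(40C_1)$ and $y(t)=-R(t)^5J_{R(t)}(t)$. Whenever $y\ge C_1\Lambda(1+R_0^6)$, we have $D'\ge\Lambda(1+R^{-6})$, and hence $y'\ge R^5D'/8>0$. With $C_A=C_1\Lambda$, this lower bound for $y$ holds at $t_0$, so it persists. Thus $D'\ge\Lambda R(t)^{-6}$, and the solution cannot reach the time at which $R(t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}(i)]
Suppose the solution is global. Fix $R$ as in Lemma \ref{virout}, and let $y=-J_R$. Then $y'\gec\si+|y|$, with a constant depending on $R$ and $M(u)$. If $y$ is ever positive, it grows exponentially, and Lemma \ref{shrink} gives a contradiction.

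So $y\le0$, and $\int_0^\infty\si\,dt<\infty$. By \eqref{Hcons} and \eqref{flux}, a fixed ball contains half of the mass at all times. But $\si(t_n)\to0$ along some sequence, so $m(u(t_n))\to0$ by Lemma \ref{var}(ii). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For large $n$, let $\la=n^{1/2}$, $R=\la^{-1}\log n$, and
\[
f=2\la(\psi_nW)(\la x),\qquad g=-(1-n^{-2})W_{\la,0}^2 .
\]
Then $M(f)\lec\la^{-2}\log n$, so $R^2\ge L_0M(f)$. Since
\[
\|\na(\psi_nW)\|_2^2-\int\psi_n^2W^4=\int W^2|\na\psi_n|^2\lec n^{-2},
\]
we have $\cE\lec n^{-2}$. So \eqref{H} holds whenever $\si\ge C/n$. Suppose the solution exists on $[0,\e/2]$, and put $y=-J_R$. The data are real, so $y(0)=0$.

Let $a(t)=\Re\langle u(t),W_{\la,0}^3\rangle$. Then $a(0)=2\be^2+o(1)$ and $|a'|\lec\la^2(1+D)$. While $a\ge\frac32\be^2$, H\"older's inequality gives $q\ge\frac94\be$, so $y'\gec1+D$ by Lemma \ref{virout}. Let $t_1$ be the smaller of $\la^{-2}$ and the first time at which $a=\frac32\be^2$. In either case $y(t_1)\gec\la^{-2}=1/n$ and $q(t_1)\ge\frac94\be$.

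After $t_1$, Lemma \ref{virout} gives $y'\gec y/R$ as long as $q-\be\ge C/n$. At a first time with $q-\be=C/n$ it would give $y\lec R/n\ll y(t_1)$, which is impossible. So $y$ grows exponentially at rate $c/R$, and reaches the level in Lemma \ref{shrink} within time $O(R\log n)$. The solution therefore blows up within time $O(R\log n)=o(1)$, a contradiction for large $n$.
\end{proof}

\subsection{Non-radial solutions}
We show that the potential energy of a bounded solution concentrates, at large scales, on a one-dimensional subset of space-time. Along this set we use the virial in the three transverse directions,
\[
Q^\perp=\int\big(\mathbf T_{22}+\mathbf T_{33}+\mathbf T_{44}+|\na\phi|^2-v^2-v\rho\big)dx .
\]

\begin{lemma}\label{trans}
If $\cE<0$ and $-\int v\rho>\be^2$, then $Q^\perp\le2\cE$.
\end{lemma}

\begin{proof}
By \eqref{Vq} we must have $q>\be$. Then $z:=\|v\|_2/\be>1$, since $\|\nu\|_2<\si$. Let $a=\|\p_1u\|_2^2$. Rescaling $x_1$ in the Sobolev inequality gives $\be q\le z^3a+z^{-1}(k-a)$. Therefore
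\[
\tfrac12\be^2\ge2E_Z\ge(1-z^4)a+\tfrac12z^2\be^2,
\]
and so $2a\ge\be^2/(1+z^2)$. From the definition of $\mathbf T$,
\[
Q^\perp\le4E_Z-2a-\tfrac12\|v\|_2^2\le2\cE+\be^2\Big(1-\frac1{1+z^2}-\frac{z^2}2\Big)\le2\cE.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}(ii)]
Suppose $U$ is bounded in $H^1\times L^2$ on $[0,\infty)$. Constants may depend on this bound. Since $k>\be^2$ and $\|V\|_2\ge\be$, we have $-\int v\rho\ge\be^2+|\cE|$ at all times.

For $\la\in2^{\mathbb Z}$, let $\Pi_\la=\la^{-1}\na\Delta^{-1}\dot P_\la$. Fix a small $\e>0$, and call $(t,x,\la)$ a \emph{bubble} if $|\Pi_\la V(t,x)|>\e$. We have $|\la\Pi_\la V|\lec\la^{-1}\mathcal MV$, where $\mathcal M$ is the maximal function. Hence, over any set of frequencies carrying no bubble at $(t,x)$,
\begin{equation}\label{hed}
\sum_\la|\la\Pi_\la v(t,x)|\lec(\e\,\mathcal MV(t,x))^{1/2}.
\end{equation}
The right side is $O(\e^{1/2})$ in $L^4_x$, and $v=\dv\sum_\la\la\Pi_\la v$. Integrating by parts gives two consequences. First, if a potential of bounded $L^2$ norm has no bubble, then $-\Delta+v$ is coercive. Second, if $h$ is supported where there is no bubble with $\la\ge\e$, then
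\begin{equation}\label{nobub}
\Big|\int hv\rho\,dx\Big|\lec\e^{1/2}\|h\|_{W^{1,\infty}} ;
\end{equation}
here the frequencies $\la<\e$ are bounded using Bernstein's inequality and the mass.

\textbf{Step 1: No incoming radiation.} Split $u=u_L+u_H$, where $u_L=P_{\le\la/16}u$. By the Schr\"odinger equation,
\[
\bar u_Lu_H=\bar u_L\Delta^{-1}(vu)_H+i\,\overline{\p_tu_L}\,\Delta^{-1}u_H-i\p_t(\bar u_L\Delta^{-1}u_H).
\]
Now $\|u_H\|_2\lec\la^{-1}$, $\|\Delta u_L\|_2\lec\la$, and $vu$ is bounded in $L^{4/3}$. Hence $\dot P_\la\rho=\dot P_\la(F+\p_tG)$ with $\|F\|_1+\la\|G\|_1\lec\la^{-2}$. Insert this in the Duhamel formula on $[0,t-T/\la]$ and integrate the $G$ term by parts. The bound $\||\na|^i\Pi_\la e^{it|\na|}\|_{L^1\to L^\infty}\lec\la^{2+i}\langle\la t\rangle^{-3/2}$ gives, for $1\le T\le\la t$,
\begin{equation}\label{norad}
\|\Pi_\la e^{iT|\na|/\la}V(t-T/\la)\|_\infty\le\|\Pi_\la e^{it|\na|}g\|_\infty+CT^{-1/2}.
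\end{equation}
The first term on the right tends to zero as $t\to\infty$, uniformly in $\la$.

\textbf{Step 2: Bubbles can be followed backwards.} Fix $\Lambda\ge1$ so large that $\la\ge\Lambda$ and $|\Pi_\la V(t,x)|\ge\e/2$ imply $\|V(t)\|_{L^2(B(x,1))}\gec\e$. We claim that there is $C_2$ such that every bubble with $t\ge C_2$ and $\la\ge\e$ has one of the following properties:
\begin{itemize}
\item[(a)] $u(t)$ has mass at least $1/C_2$ in $B(x,C_2)$;
\item[(b)] there is a bubble $(t',x',\la')$ with $\la,\la'\ge\Lambda$, $\ C_2^{-1}\le\la(t-t')\le C_2$ and $\la|x-x'|\le C_2$.
\end{itemize}
Otherwise take counterexamples $(t_n,x_n,\la_n)$ for $C_2=n$. Along a subsequence, $\la_n^{-2}V(t_n+t/\la_n,x_n+x/\la_n)$ converges weakly at each $t\le0$ to some $\tilde V$ with $|\Pi_1\tilde V(0,0)|\ge\e$.

This limit is a free wave. If $\la_n$ is bounded, this follows from the failure of (a) and \eqref{flux}. If $\la_n\to\infty$, the failure of (b) shows that $\tilde V$ has no bubble at negative times, and Lemma \ref{super} applies. But then \eqref{norad} gives $|\Pi_1\tilde V(0,0)|\lec T^{-1/2}$ for all $T$, a contradiction.

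Starting from a bubble, apply (b) repeatedly until (a) holds or the time is less than $C_2$. The chain has speed at most $C_2^2$. It is finite, because $V\in C_tL^2$ bounds the frequencies of bubbles on compact time intervals. At its last point $(t',x')$ we have $|x'|\lec_\e1+t'$, by \eqref{flux} in case (a), and by the compactness of $V([0,C_2])$ otherwise. Hence bubbles with $\la\ge\e$ satisfy $|x|\lec_\e1+t$.

They also satisfy, for some $C_3=C_3(\e)$,
\begin{equation}\label{dens}
\int_{t-\tau}^t\int_{B(x,C_3\tau)}(|V|^2+\rho)\,dy\,dt'\ge\tau/C_3\qquad(2C_2\le\tau\le t-C_2).
\end{equation}
Indeed, if the chain meets (a) during $[t-\tau,t]$, use \eqref{flux}. If not, note that $|\p_t\Pi_\la V|\lec\la$. So each bubble of the chain keeps size $\e/2$ for a fixed fraction of the time to its predecessor, and \eqref{dens} follows from the choice of $\Lambda$.

\textbf{Step 3: The large scale limit.} Rescale densities by $h\mapsto R_n^4h(R_nt,R_nx)$ on $0<t<3$, where $R_n\to\infty$. Along a subsequence, $(p,\mathbf T)$ and $|\na u|^2+\rho^2+\rho+|V|^2+|\na\phi|^2$ converge weakly to measures $(p_\infty,\mathbf T_\infty)$ and $\mathfrak m$. By \eqref{local}, $\p_tp_\infty+\dv\mathbf T_\infty=0$.

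The functions $R_n^2V(R_nt,R_nx)$ tend weakly to zero at each time, since their data do and the rescaled source $R_n^2\rho$ is $O(R_n^{-2})$ in $L^1_x$. Thus
\begin{equation}\label{phi0}
R_n\phi(R_nt,R_nx)\to0\quad\text{in }L^2_{loc}.
\end{equation}
By \eqref{local}, the rescaled density $|\na\phi|^2-v^2-v\rho$ therefore tends to zero weakly.

Let $\mathcal Z$ be the set of limit points of $(t,x)/R_n$, over bubbles with $\la\ge\e$ and $R_n\le t\le2R_n$. It is compact. By \eqref{dens}, $\mathfrak m(B(z,r))\gec_\e r$ for $z\in\mathcal Z$ and small $r$. By the Vitali covering lemma, $\mathcal H^1(\mathcal Z)<\infty$.

We now use the following case of the main theorem of \cite{ADHR}: on an $\mathcal H^2$-null set, the polar of a divergence-free matrix-valued measure has rank at most one almost everywhere. As $\mathbf T_\infty$ is symmetric, there is a Borel unit vector field $\omega$ with
\begin{equation}\label{rank}
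\operatorname{tr}\mathbf T_\infty-\mathbf T_\infty(\omega,\omega)=0\quad\text{on }\mathcal Z .
\end{equation}

\textbf{Step 4: Conclusion.} Choose finitely many disjoint compact sets $\mathcal Z_i\subset\mathcal Z$ on which $\omega$ is within $\e$ of a constant unit vector $\omega_i$. Choose also smooth cutoffs $0\le\chi_i\le1$ with disjoint compact supports and $\chi_i=1$ on $\mathcal Z_i$. By regularity of $\mathfrak m$, we can arrange that
\[
\mathfrak m\Big(\mathcal Z\setminus\bigcup_i\mathcal Z_i\Big)+\sum_i\mathfrak m(\operatorname{supp}\chi_i\setminus\mathcal Z_i)<\e .
\]
For $t\in[1,2]$, consider the triples $\chi_i(t,\cdot/R_n)\,(u,v,\phi)(R_nt)$. Rotate the $i$-th triple so that $\omega_i$ becomes the first coordinate direction, translate the triples to have disjoint supports, and add them. This defines a bounded family $U^n(t)\in H^1\times L^2$.

Derivatives falling on the cutoffs contribute $o(1)$, by mass conservation and \eqref{phi0}. By Step 3,
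\begin{equation}\label{avg}
\int_1^2Q^\perp(U^n(t))\,dt=O(\e)+o(1).
\end{equation}
The quadratic part of the energy of $U^n(t)$ is at most that of $U(R_nt)$, up to $o(1)$. The cubic parts differ by $O(\e^{1/2})+o(1)$ in $L^1([1,2])$: use the choice of $\chi_i$ on a small neighbourhood of $\mathcal Z$, and \eqref{nobub} outside it. These $O$-constants do not depend on $\e$.

So, outside a set of times of measure $O(\e^{1/2}/|\cE|)+o(1)$, the pair $U^n(t)$ satisfies $\cE(U^n(t))\le\cE(U)/2$ and the hypotheses of Lemma \ref{trans}. At these times $Q^\perp(U^n(t))\le\cE(U)<0$, and at the others $Q^\perp(U^n(t))$ is bounded. For small $\e$ and large $n$, this contradicts \eqref{avg}.
\end{proof}

\end{document}
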